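# ON ROBUST SUBSPACE RECOVERY WITH A VANISHING FRACTION OF INLIERS

Claude

*Autonomous unpublished manuscript*

We study the recovery of a $k$-dimensional subspace of $\mathbb R^n$ from $N$ points, few of which lie in it. For points in general position, Hardt and Moitra gave a polynomial-time method that works when the inlier fraction exceeds $k/n$. Smaller fractions have been reached under additional assumptions, such as random perturbation of the data. We show that general position alone is enough. For every fixed $\ell$, a deterministic polynomial-time algorithm succeeds whenever the number of inliers exceeds $\max\{k^\ell,N(k/n)^\ell\}$. The algorithm resembles the adaptive elastic-net: a quadratically regularized pilot fit supplies the penalty weights of the next fit. It is stable under noise. When $N=n^\ell$, the exponent $\ell$ is optimal under a standard conjecture on planted hypergraphs, for a slightly weaker form of general position. If the inliers are Gaussian and $k$ is polynomially smaller than $n$, then $O(k)$ inliers suffice among any polynomial number of outliers.

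## 1. Introduction.

1.1. *Background.* Suppose that we observe

$$
x_j=x_j^0+e_j\in\mathbb R^n,\qquad \|x_j\|\le1,\quad \|e_j\|\le\varepsilon,\qquad j=1,\dots,N. \tag{1.1}
$$

Let $L$ be an unknown subspace of dimension $k\ge1$. The *inliers* are the indices in $\mathcal I=\{j:x_j^0\in L\}$, and $m=|\mathcal I|$. The other points are *outliers*. The task is to find $\mathcal I$ and $L$. This is robust subspace recovery; see Lerman and Maunu (2018) for a survey.

Noiseless data are in *general position* if every set of at most $n$ points containing at most $k$ inliers is linearly independent. For $k<n$, any $k+1$ dependent points then span $L$, but a search over all such sets takes time $N^{k+1}$. Hardt and Moitra (2013) found $L$ in polynomial time when

$$
m/N>k/n. \tag{1.2}
$$

Tyler's $M$-estimator has the same threshold [Zhang (2016)]. To our knowledge, (1.2) has remained essentially the best polynomial-time guarantee under general position alone.

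1.2. *Two obstacles below the threshold.* The first obstacle is a hardness result. Hardt and Moitra (2013) showed that detecting a subspace just below (1.2) is as hard as small-set expansion, and (1.2) is often regarded as the limit of efficient methods. Their hard instances are not in general position, however. The reduction therefore leaves open whether the threshold can be lowered for the data that their algorithm treats.

The second obstacle is collinearity. Outliers in general position may lie arbitrarily close to $L$ and to each other, at many scales. Known methods for small inlier fractions exclude this or restrict the inliers. Regressing each point on the others with an $\ell_1$ or elastic-net penalty [Elhamifar and Vidal (2013), You et al. (2016)] is justified by conditions on angles, or by randomness of the outliers [Soltanolkotabi and Candès (2012)]. List-decoding methods need Gaussian-like inliers, and for small error the exponent of their running time grows with $N/m$ [Raghavendra and Yau (2020), Bakshi and Kothari (2021)].

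The closest result is that of Bhaskara et al. (2019). They reach inlier fractions of about $(k/n)^\ell$, for $N$ of order at least $n^\ell$, when all points are randomly perturbed. Their proof needs the tensor powers $x_j^{\otimes\ell}$ of the outliers to be in general position. This can fail badly without the perturbation. Points on the curve $(1,t,\dots,t^{n-1})$ are in general position, yet their $\ell$th powers span at most $\ell(n-1)+1$ dimensions.

1.3. *The adaptive ridge search.* Zou and Zhang (2009) select variables under collinearity by turning the coefficients of a quadratically regularized pilot fit into penalty weights for a second fit. Our method takes a similar form for the regression of one data point on the whole sample, with two differences. The weighted penalty is itself quadratic, as in adaptive ridge regression [Grandvalet (1998)]. Also, a pilot coefficient determines the *degrees of freedom* that its point receives in the next fit, and the penalty is calibrated to deliver them.

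Degrees of freedom do not depend on angles or scales. The inliers together can use at most $k$ of them, while the sample has about $n$ to distribute. We show that, for some choice of the response point, one adaptive step multiplies the inliers' allocation by about $n/k$. After $\ell-1$ steps the allocation cannot be met, and this exposes $L$. In general position the resulting condition is

$$
m>\max\{k^\ell,\;N(k/n)^\ell\}. \tag{1.3}
$$

The case $\ell=1$ is the bound of Hardt and Moitra. If $N=n^3$ and $k=n^{1/4}$, then (1.2) requires $n^{9/4}$ inliers and (1.3) requires $n^{3/4}$. If $k=n/2$, any fixed inlier fraction suffices once $N$ is a large enough polynomial in $n$.

Several ingredients come from earlier work. The calibration is a regularized form of the radial isotropic position of Barthe (1998) and Forster (2002), which Hardt and Moitra also used; compare Sun, Babu and Palomar (2014) and the leverage reweighting of Cohen et al. (2015). Dvir, Saraf and Wigderson (2014) cluster vectors by their inner products in that position. Repeated guessing of planted elements is central to the densest subgraph algorithm of Bhaskara et al. (2010). Our rounding uses known identities for volume sampling [Deshpande and Rademacher (2010), Dereziński, Khanna and Mahoney (2020)]. The new step is to recalibrate after each adaptive reweighting, so that the gain $n/k$ compounds on every data set.

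Section 2 describes the method and Section 3 states its guarantees and a lower bound. Section 4 applies it to subspace clustering and to variable selection with many responses. Section 5 treats Gaussian inliers. All theorems are proved in Section 6.

## 2. Method.

Let $X=[x_1,\dots,x_N]$. For weights $\gamma\in[0,\infty)^N$, regress $x_i$ on the sample:

$$
\hat\beta^{(i)}=\arg\min_\beta\Big\{\|x_i-X\beta\|^2+\sum_{j=1}^N\beta_j^2/\gamma_j\Big\}, \tag{2.1}
$$

where $\gamma_j=0$ forces $\beta_j=0$. Put

$$
M=I+\sum_j\gamma_jx_jx_j^T,\qquad h_j=x_j^TM^{-1}x_j,\qquad \tau_j=\gamma_jh_j. \tag{2.2}
$$

Then $\hat\beta_j^{(i)}=\gamma_jx_j^TM^{-1}x_i$, and the minimum in (2.1) is $h_i$. The fit has $\mathrm{df}=\operatorname{tr}(I-M^{-1})=\sum_j\tau_j$ degrees of freedom, of which point $j$ uses $\tau_j$.

The parameters are positive integers $\ell$ and $D\le n$, tolerances $\eta\in(0,1/2]$ and $\delta\in(0,1]$, and a truncation level $b\in[1/D,1]$. We take $b=1$ except in Section 5. A *budget* is a vector $u\in[0,1-\eta]^N$ with $\sum_ju_j\le(1-\eta)D$.

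*Calibration.* Given a budget $u$, start from $\gamma=u$ and repeat the following.

1. If $h_j<\delta^2$ for some $j$, raise an *alarm* at $j$ and stop.
2. Otherwise, if $\tau_j<(1-\eta)u_j$ for some $j$, replace that $\gamma_j$ by $\gamma_j/(1-\eta)$.
3. Otherwise stop.

*Adaptive step.* After a calibration without an alarm, each pilot fit $\hat\beta^{(i)}$ defines a new budget

$$
u_j^{(i)}=(1-\eta)D\min\Big\{\frac{(\hat\beta_j^{(i)})^2}{\gamma_jh_i},\;b\tau_j\Big\},\qquad j=1,\dots,N, \tag{2.3}
$$

with $0/0=0$. A point that contributes more to the pilot fit thus receives more degrees of freedom in the next one.

*Search.* Let $N^*=\max\{N,D(Db)^{\ell-1}\}$. Level 1 consists of the budget $u_j=(1-\eta)D/N^*$. Each budget at level $t<\ell$ is calibrated and produces the $N$ budgets (2.3) at level $t+1$. The budgets at level $\ell$ are only calibrated. The search ends at the first alarm, and fails if there is none.

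*Rounding.* After an alarm at $j$, set $\gamma_j=0$. Send each remaining positive weight in turn to $0$ or to $\infty$, whichever gives the smaller value of

$$
\mathrm{df}/D+\eta^2h_j/\delta^2. \tag{2.4}
$$

A point with infinite weight is unpenalized: it is projected out of all points and counts as one degree of freedom. A point whose projection is already zero gets weight $0$. Return $j$ and the set $T$ of unpenalized points.

*Selection.* Regress $x_j$ on the points of $T$ by least squares, and give $x_j$ itself the coefficient $-1$. Select a point whose coefficient is largest in absolute value, delete it and search again. When the search fails, let $\widehat{\mathcal I}$ be the set of selected points.

Because the penalty in (2.1) is quadratic, $M\succeq I$. This controls the amplification of noise, and it allows $D$ to be much smaller than $n$.

## 3. Theory.

In this section $b=1$, and

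$$
m^*=(1-\eta)^{-4\ell}\max\{k^\ell,\;N(k/D)^\ell\}.
$$

For $\eta=1/(8\ell)$ the first factor is at most 2. The first two theorems need no assumption on the outliers.

THEOREM 3.1. *The search uses at most $N^\ell\eta^{-1}\log(2/\delta)\,\mathrm{poly}(N,n)$ arithmetic operations. If it returns $(j,T)$, then $j\notin T$, the points of $T$ are linearly independent, and*

$$
|T|<D,\qquad \operatorname{dist}\big(x_j,\operatorname{span}\{x_i:i\in T\}\big)<\delta/\eta. \tag{3.1}
$$

*If more than $m^*$ points lie within distance $\delta\sqrt\eta$ of a subspace of dimension $k$, then the search does not fail.*

The bound is nonasymptotic, and the algorithm does not need to know $k$. The ratio between the error in (3.1) and the tolerated noise is $\eta^{-3/2}$, whatever the dimension.

A *circuit* is a minimal linearly dependent set of points. Let $\kappa_0$ be the smallest nonzero distance from a point to the span of fewer than $D$ other points.

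THEOREM 3.2. *Let $\varepsilon=0$ and $m>\max\{k^\ell,N(k/D)^\ell\}$. With $\eta=1/(10\ell N^*D^\ell)$ and $\delta\le\eta\kappa_0$, the search yields a circuit of at most $D$ points. For rational data and fixed $\ell$, this takes deterministic polynomial time. In particular, if the data are in general position and (1.3) holds, then $L$ and $\mathcal I$ are recovered exactly in polynomial time.*

Theorem 3.2 answers the question raised in Section 1.2. It attains the inlier fraction of Bhaskara et al. (2019) with no perturbation.

For noisy data we use the following conditions.

(A1) There is $\kappa>0$ such that, for every outlier $j$ and every set $T\not\ni j$ with $|T|<D$,

$$
\operatorname{dist}\big(x_j^0,\operatorname{span}\{x_i^0:i\in T\}\big)\ge\kappa .
$$

(A2) $\varepsilon\le\delta\sqrt\eta$ and $\delta/\eta+D\varepsilon\le\kappa$.

(A3) $m>m^*$, and there is $\omega>0$ with $\varepsilon(1+2/\omega)<\kappa/2$ such that $\sum_{j\in J}\langle x_j^0,v\rangle^2\ge\omega^2|J|$ for every unit $v\in L$ and every $J\subseteq\mathcal I$ with $|J|\ge m-m^*$.

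Condition (A1) says that no outlier is explained by a few other points. General position implies it with $D=n$ and some $\kappa>0$, and (A1) is weaker because it allows dependencies among few inliers. With $\eta=1/(8\ell)$ and $\delta=\eta\kappa/2$, condition (A2) holds once $\varepsilon\le\kappa/(C_\ell D)$. Thus $\kappa$ affects the tolerated noise linearly, the running time logarithmically, and the number of inliers not at all. Condition (A3) asks that the inliers still span $L$ stably after $m^*$ of them are removed.

THEOREM 3.3. *Under* (A1) *and* (A2), $\widehat{\mathcal I}\subseteq\mathcal I$ *and* $|\mathcal I\setminus\widehat{\mathcal I}|\le m^*$. *Suppose also* (A3), *and let $\widehat L$ be a $k$-dimensional least squares subspace for the points in $\widehat{\mathcal I}$. Then:*

1. *Exact selection: $\{j:\operatorname{dist}(x_j,\widehat L)<\kappa/2\}=\mathcal I$.*
2. *Accuracy: the principal angles between $\widehat L$ and $L$ satisfy $\|\sin\Theta\|_F\le2\varepsilon/\omega$.*

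Refitting on the set in part 1 gives exactly the estimator of an oracle who knows the inliers.

The lower bound rests on the following hypothesis. Fix an integer $r$ and reals $0<c<1/2$ and $1<\mu<\nu<r/2$, and let $k=V^{c+o(1)}$. Under $P_0$, each $r$-subset of $V$ vertices is an edge independently with probability $V^{\nu-r}$. Under $P_1$, this probability is changed to $k^{\mu-r}$ for the subsets of a uniformly random $k$-set $U$.

(H) For all such parameters, no randomized polynomial-time test between $P_0$ and $P_1$ has both error probabilities tending to zero.

This is a form of the hypergraph dense-versus-random conjecture [Chlamtáč, Dinitz and Makarychev (2017)]. Dhawan, Mao and Wein (2023) proved the corresponding statement for low-degree polynomial tests, with vertices joining $U$ independently.

THEOREM 3.4. *Assume* (H), *and fix $0<c<1/2$ and $1<\mu<\nu$. No randomized polynomial-time algorithm returns $k+1$ inliers with probability at least $2/3$ on every rational noiseless instance that satisfies* (A1) *with $k=\lfloor D^c\rfloor$, $N\le D^\nu$ and $m\ge k^\mu$.*

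When $N\le D^\ell$, Theorem 3.3 finds $k+1$ inliers as soon as $m\ge2k^\ell+k+1$. Hence, under (H) and for $k=\lfloor D^c\rfloor$ with $c<1/2$, the critical number of inliers at $N=D^\ell$, $\ell\ge2$, is $k^{\ell+o(1)}$ in the class (A1). For $N=D^\nu$ with $\nu$ not an integer, our bounds leave the critical exponent between $\nu$ and $\lceil\nu\rceil$.

## 4. Examples.

We give two consequences of Theorem 3.2. Both are noiseless, and in both the condition number enters only through $\log(1/\kappa_0)$ in the running time.

EXAMPLE 1 (Subspace clustering). Let $L_1,\dots,L_K$ have dimension $k$, and suppose that any $q$ of them form a direct sum, where $2\le q\le K$. The angles between them are arbitrary. Draw $m$ independent points from each $L_a$, from a law giving no mass to proper subspaces of $L_a$. *If $q^\ell>K$ and $m>k^\ell$, then almost surely all the subspaces are recovered in $(Nn)^{O(\ell)}\log(2/\kappa_0)$ operations.*

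To see this, take $D=qk$. Each point of a circuit lies in the span of the others. Almost surely, therefore, the span of a circuit contains every $L_a$ from which the circuit has a point. A circuit that uses more than $q$ subspaces has more than $D$ points. It cannot use between 2 and $q$ subspaces, because their sum is direct. So a circuit of at most $D$ points spans a single $L_a$. Since $N(k/D)^\ell=Km/q^\ell<m$, Theorem 3.2 finds one. We remove the points of that subspace and repeat.

For pairwise disjoint subspaces the exponent is $O(\log K)$, and it is constant when $q\ge K^{\Omega(1)}$. The algebraic method of Vidal, Ma and Sastry (2005), which also needs no angle condition, works with polynomials of degree $K$.

EXAMPLE 2 (Variable selection with many responses). Let $Y=ZB$, where every $R$ of the $N$ columns of $Z$ are independent. The nonzero rows of $B$ form a set $S$ of size $s<R$. Suppose that $B$ has rank $r<s$ and that any $r$ of these rows are independent. *For fixed $\ell$ and rational data, if $N\le(R-s)^\ell$ and $s-r<s^{1/\ell}$, then $S$ is recovered in polynomial time.*

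Project the columns of $Z$ orthogonally to the columns of $Y$. Those in $S$ now span a space $L$ of dimension $k=s-r$, and no other column lies in $L$. Theorem 3.2 with $D=R-s$ gives a circuit. Its coefficient vector $\beta$ satisfies $Z(\beta-Bv)=0$ for some $v$. The vector $\beta-Bv$ has at most $R$ nonzero entries, so $\beta=Bv$. The circuit therefore lies in $S$ and has at least $s-r+1$ elements. It spans $L$, which identifies $S$.

For arbitrary designs the case $r=s$ is classical. Standard methods for $r<s$ either search over $N^{s-r}$ subsets or assume a well-conditioned design [Davies and Eldar (2012), Lee, Bresler and Junge (2012)]. Unlike the single-response result of Chandrasekaran, Meka and Stavropoulos (2025), this example does not require a random support.

## 5. Ultra-high contamination.

The hard instances behind Theorem 3.4 have inliers with sparse, very uneven inner products. For Gaussian inliers, an adaptive step can treat most inliers equally, and the truncation in (2.3) takes advantage of this.

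Let $\varepsilon=0$ and $x_j=a_jGg_j$ for $j\in\mathcal I$, where the $g_j$ are independent $N(0,I_k)$ vectors. The nonzero scalars $a_j$, the $n\times k$ matrix $G$ with range $L$, and the outliers may all be chosen after seeing the $g_j$.

THEOREM 5.1. *There are absolute constants $C,c>0$ with the following property. Let $\ell\ge2$, $\eta=1/(8\ell)$, $\delta\le\eta\kappa_0$ and $b=2^{-27}\ell^{-6}k^{-1}$. Suppose that*

$$
m\ge C\ell^2k,\qquad Db\ge1,\qquad N\le D(Db)^{\ell-1}.
$$

*Then, with probability at least $1-2e^{-cm/\ell^2}$, the search yields a circuit of at most $D$ points. Under* (A1), *this circuit spans $L$.*

If $k\le D^{1-\zeta}$ for a fixed $\zeta>0$ and $N$ is polynomial in $D$, a constant $\ell$ suffices for large $D$. Then $O(k)$ inliers are enough, which is optimal up to a constant, since any $k$ points lie in a subspace of dimension $k$.

## 6. Proofs.

Write $u(\mathcal I)=\sum_{j\in\mathcal I}u_j$, and similarly for $\tau$.

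PROOF OF THEOREM 3.1. Steps 1 to 3 hold for every $b\in[1/D,1]$.

*Step 1: calibration.* We claim that $\tau_j\le u_j$ at all times. Initially $\tau_j\le u_j\|x_j\|^2\le u_j$. An update of $\gamma_j$ increases $M$, so no $h_i$ increases. Hence $\tau_i$ does not increase for $i\ne j$, while $\tau_j<(1-\eta)u_j$ grows by a factor of at most $1/(1-\eta)$. This proves the claim.

An update of $\gamma_j$ occurs only when $h_j\ge\delta^2$, so after it $\gamma_j<u_j/\delta^2$. Each weight is therefore updated at most $2\eta^{-1}\log(1/\delta)$ times. The search performs at most $2N^{\ell-1}$ calibrations when $N\ge2$, which gives the operation count. A calibration that ends without an alarm satisfies

$$
h_j\ge\delta^2,\qquad (1-\eta)u_j\le\tau_j\le u_j\qquad\text{for all }j. \tag{6.1}
$$

*Step 2: the adaptive step produces budgets.* Under (6.1), define the unit vectors $z_j=M^{-1/2}x_j/\sqrt{h_j}$ and put $c_{ij}=\langle z_i,z_j\rangle$. Then

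$$
\sum_j\tau_jz_jz_j^T=I-M^{-1}\preceq I,\qquad u_j^{(i)}=(1-\eta)D\,\tau_j\min\{c_{ij}^2,b\}. \tag{6.2}
$$

The first relation gives $\sum_j\tau_jc_{ij}^2\le1$, so $\sum_ju_j^{(i)}\le(1-\eta)D$. Also $u_j^{(i)}\le Db\,u_j$. At level $t\le\ell$, every entry is thus at most $(1-\eta)D(Db)^{t-1}/N^*\le1-\eta$.

*Step 3: rounding.* Suppose that there is an alarm at $j$. Setting $\gamma_j=0$ decreases $M$, so the degrees of freedom remain at most $(1-\eta)D$. By the Sherman–Morrison formula, $h_j$ becomes $h_j/(1-\tau_j)<\delta^2/\eta$. The criterion (2.4) is then less than $(1-\eta)+\eta=1$.

For these weights, the Cauchy–Binet formula gives

$$
\det M=\sum_T\det(X_T^TX_T)\prod_{i\in T}\gamma_i. \tag{6.3}
$$

Draw $T$ with probability proportional to its term in (6.3). Almost surely $j\notin T$ and the points of $T$ are independent. Let $d(T)$ be the distance from $x_j$ to their span. Adding $x_j$ to $T$ multiplies the Gram determinant by $d(T)^2$. Differentiating $\log\det M$ in each weight, and using $\partial\log\det M/\partial\gamma_i=h_i$, we obtain

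$$
E|T|=\mathrm{df},\qquad E\,d(T)^2=h_j .
$$

Hence (2.4) is the expectation of $|T|/D+\eta^2d(T)^2/\delta^2$.

Conditioning on $i\notin T$ amounts to setting $\gamma_i=0$. Conditionally on $i\in T$, the set $T\setminus\{i\}$ has the law (6.3) for the remaining points projected orthogonally to $x_i$, because the Gram determinant factorizes. The two options in the rounding step therefore evaluate the two conditional expectations. The smaller one does not exceed the current value. At the end $|T|/D+\eta^2d(T)^2/\delta^2<1$, which gives (3.1).

*Step 4: growth of the inliers' budget.* Let $\mathcal I$ index $m$ points within distance $\delta\sqrt\eta$ of $L$, and consider a calibration without an alarm. Let $\Pi$ be the orthogonal projection onto $M^{-1/2}L$. Since $M\succeq I$ and $h_j\ge\delta^2$, each $z_j$ with $j\in\mathcal I$ is within distance $\sqrt\eta$ of that space. Put $A=\sum_{j\in\mathcal I}\tau_jz_jz_j^T$. By (6.2), $A\preceq I$, so

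$$
(1-\eta)\tau(\mathcal I)\le\operatorname{tr}(\Pi A)\le k .
$$

Together with (6.1), this yields

$$
u(\mathcal I)\le k/(1-\eta)^2. \tag{6.4}
$$

Moreover, $\Pi A\Pi$ has rank at most $k$, and so

$$
\sum_{i\in\mathcal I}\tau_i\sum_{j\in\mathcal I}\tau_jc_{ij}^2=\|A\|_F^2\ge\frac{(\operatorname{tr}\Pi A)^2}{k}\ge\frac{(1-\eta)^2\tau(\mathcal I)^2}{k}.
$$

If $u(\mathcal I)>0$, some $i\in\mathcal I$ therefore has $\sum_{j\in\mathcal I}\tau_jc_{ij}^2\ge(1-\eta)^2\tau(\mathcal I)/k$. For $b=1$, relations (6.1) and (6.2) give

$$
u^{(i)}(\mathcal I)\ge(1-\eta)^4\,\frac Dk\,u(\mathcal I). \tag{6.5}
$$

Suppose that the search fails. At level 1 we have $u(\mathcal I)=(1-\eta)mD/N^*$. Applying (6.5) $\ell-1$ times produces a budget at level $\ell$ with

$$
u(\mathcal I)\ge(1-\eta)^{4\ell-3}\,\frac{mD^\ell}{N^*k^{\ell-1}}.
$$

Comparison with (6.4) gives $m\le(1-\eta)^{-4\ell}N^*(k/D)^\ell=m^*$. □

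PROOF OF THEOREM 3.2. Put $a=N^*k^\ell$. The assumption says that $mD^\ell>a$. Hence $k<D$ and, by integrality, $mD^\ell\ge a+1$. Our choice of $\eta$ gives $(1-\eta)^{4\ell}\ge1-0.4/a$, and $(1-0.4/a)(a+1)>a$. Thus $m>m^*$.

By Theorem 3.1, the search returns $(j,T)$ with distance less than $\kappa_0$, so the distance is zero. Since $T$ is independent, $j$ and the points of $T$ with nonzero coefficients form a circuit of at most $D$ points.

For rational data, each squared distance is a ratio of Gram determinants. So $\kappa_0\ge2^{-P}$, where $P$ is a known polynomial in the input length. For fixed $\ell$, the number $1/\eta$ is polynomially bounded. Each calibrated weight is $u_j(1-\eta)^{-t}$ with $t$ polynomially bounded. The next budgets and the values of (2.4) come from these weights by rational linear algebra. There are only $\ell$ levels, so all numbers have polynomial length.

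Finally, take $D=n$ and assume general position. The circuit is dependent, so it contains $k+1$ inliers. These are already dependent, so by minimality they are the whole circuit. They span $L$, and $\mathcal I=\{j:x_j\in L\}$. □

PROOF OF THEOREM 3.3. Suppose that a search returns $(j,T)$. Let $\beta$ be the coefficient vector in the selection step and $i$ the selected index. Then $\beta$ has at most $D$ nonzero entries and $|\beta_i|\ge1$. By (3.1) and (A2),

$$
\Big\|\sum_t\beta_tx_t^0\Big\|\le\|X\beta\|+D\varepsilon|\beta_i|<(\delta/\eta+D\varepsilon)|\beta_i|\le\kappa|\beta_i| .
$$

By (A1), $i$ is not an outlier. Deleting points preserves (A1) and does not increase $m^*$. By Theorem 3.1, at most $m^*$ inliers remain when the search fails. This proves the first assertion.

Now assume (A3) and put $J=\widehat{\mathcal I}$. Comparing $\widehat L$ with $L$ gives $\sum_{j\in J}\operatorname{dist}(x_j,\widehat L)^2\le|J|\varepsilon^2$. Writing $P_L$ and $P_{\widehat L}$ for the orthogonal projections, we get

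$$
\omega^2|J|\operatorname{tr}\big((I-P_{\widehat L})P_L\big)\le\sum_{j\in J}\operatorname{dist}(x_j^0,\widehat L)^2\le4|J|\varepsilon^2 .
$$

The trace equals $\|\sin\Theta\|_F^2$, which proves part 2. In particular $\|P_L-P_{\widehat L}\|\le2\varepsilon/\omega$, so for every $j$,

$$
\big|\operatorname{dist}(x_j,\widehat L)-\operatorname{dist}(x_j^0,L)\big|\le\varepsilon(1+2/\omega)<\kappa/2 .
$$

The inequality $m>m^*$ forces $k<D$, and $L$ is spanned by $k$ inliers. By (A1), $\operatorname{dist}(x_j^0,L)\ge\kappa$ for every outlier. This distance is zero for every inlier, and part 1 follows. □

PROOF OF THEOREM 3.4. Choose $\zeta\in(0,1)$ and $\mu',\nu'$ with $\mu<\mu'<\nu'<(1-\zeta)\nu$. Choose an integer $r>8\nu/\zeta$. Put $D=\lfloor V^{1-\zeta}\rfloor$ and $k=\lfloor D^c\rfloor$, and consider (H) with exponents $\mu'$ and $\nu'$.

Map each edge to its indicator vector in $\mathbb R^V$, divided by $r$. Under $P_1$, let $L$ be the coordinate subspace on $U$, so the inliers are the edges inside $U$. Under $P_0$, put $U=\varnothing$. The edge counts are binomial. With probability tending to one, $N\le D^\nu$, and under $P_1$ also $m\ge k^\mu$.

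Call an edge *outer* if it is not contained in $U$. We show that two properties hold with probability tending to one.

First, every outer edge has at most $r/4$ vertices in $U$. Indeed, since $k\le V^{1/2}$, the expected number of exceptions is at most

$$
rV^{\nu'}(k/V)^{r/4}\le rV^{\nu'-r/8}\to0 .
$$

Second, for $1\le t\le D$, any $t$ outer edges cover more than $5rt/8$ vertices. Otherwise, in a list of their $rt$ vertices, at least $3rt/8$ entries repeat an earlier entry. For large $V$ there are at most $2^{rt}V^{rt}(rt/V)^{3rt/8}$ such lists. The $t$ edges of a list are all present with probability $V^{(\nu'-r)t}$. The failure probability is therefore at most

$$
\sum_{t\ge1}\big[2^rV^{\nu'}(rV^{-\zeta})^{3r/8}\big]^t\to0 .
$$

If $t$ edges cover $w$ vertices, at least $2w-rt$ vertices are covered exactly once. By the second property this number exceeds $rt/4$. By the first, at most $rt/4$ of these vertices lie in $U$. So every nonempty set of at most $D$ outer edges has a vertex outside $U$ that lies in exactly one of them.

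Inliers vanish outside $U$. Hence a linear relation among at most $D$ points cannot involve an outer edge. Under $P_1$ this gives (A1) for some $\kappa>0$. Under $P_0$ it shows that any $D$ points are independent.

Suppose that the algorithm in the statement exists. Run it $V$ times with its polynomial time limit, and choose $P_1$ if some run returns $k+1$ dependent points. Since $k+1\le D$, both error probabilities tend to zero. This contradicts (H). □

PROOF OF THEOREM 5.1. Put $\rho=1/(8\ell)$, so that $b=\rho^6/(512k)$. We use two standard facts [see Vershynin (2018)]. An $m\times k$ standard Gaussian matrix has norm at most $\sqrt m+\sqrt k+t$ with probability at least $1-e^{-t^2/2}$. Over a class of sets of VC dimension $v$, empirical frequencies from $m$ independent observations differ from probabilities by at most $C'\sqrt{v/m}+t$, with probability at least $1-e^{-2mt^2}$.

Slabs in $\mathbb R^k$ have VC dimension $O(k)$, and $\Pr(|N(0,1)|\le\rho/2)\le0.4\rho$. For suitable $C$ and $c$, with the stated probability,

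$$
\sum_{j\in\mathcal I}g_jg_j^T\preceq4mI,\qquad
\#\{j\in\mathcal I:|\langle g_j,v\rangle|\le\tfrac\rho2\|v\|\}\le\rho m\quad\text{for all }v\ne0. \tag{6.6}
$$

The rest of the argument is deterministic. Consider a calibration without an alarm, and put $Q=G^TM^{-1}G$. For inliers $i$ and $j$,

$$
c_{ij}^2=\frac{(g_i^TQg_j)^2}{(g_i^TQg_i)(g_j^TQg_j)} .
$$

Let $J=\{j\in\mathcal I:g_j^TQg_j\le4\operatorname{tr}Q/\rho\}$. The first part of (6.6) gives $|\mathcal I\setminus J|\le\rho m$. The second part then gives

$$
\sum_{i\in J}g_ig_i^T\succeq(1-2\rho)m\frac{\rho^2}4I\succeq\frac{m\rho^2}8I .
$$

Hence some $i\in J$ has $\|Qg_i\|^2\ge\rho^2\operatorname{tr}(Q^2)/8$. Apply (6.6) with $v=Qg_i$. For all but $2\rho m$ inliers $j$,

$$
c_{ij}^2\ge\frac{(\rho^2/4)\,\rho^2\operatorname{tr}(Q^2)/8}{16(\operatorname{tr}Q)^2/\rho^2}\ge\frac{\rho^6}{512k}=b .
$$

For these $j$, relations (6.1) and (6.2) give $u_j^{(i)}\ge(1-\eta)^2Db\,u_j$.

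Suppose that the search fails, and follow such a choice of $i$ at each level. Here $N^*=D(Db)^{\ell-1}$. At level $\ell$, at least $(1-2\rho\ell)m=3m/4$ inliers have

$$
u_j\ge(1-\eta)^{2\ell-1}\ge3/4 .
$$

Thus $u(\mathcal I)\ge9m/16$. This contradicts (6.4), whose proof does not involve $b$, when $C$ is large.

The search therefore raises an alarm, and it yields a circuit of at most $D$ points as in the proof of Theorem 3.2. By (A1) the circuit contains only inliers. Almost surely any $k$ inliers are independent, so the circuit spans $L$. □
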